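\documentclass[11pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}

\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\title{Generic Structural Stability of Contractions in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed manifold of any dimension, structurally stable maps are open and dense among the contractions, and more generally among the maps that expand outside the basins of their sinks. The same method shows that generic compositions of smooth maps between closed manifolds are topologically stable, with no condition on the dimensions.
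\end{abstract}

\maketitle

Expanding maps of a closed manifold are structurally stable by a theorem of Shub \cite{Sh}. A contraction has much simpler recurrence, but it always has critical points, and a conjugacy must respect the way in which the iterated images of the critical set fold and cross. The question whether a generic contraction is structurally stable goes back to the work of Smale and Shub \cite{Sm,Sh}. It was answered for the circle by Block and Franke \cite{BF}, and for orientable surfaces by Franke \cite{Fr}. Iglesias, Portela, and Rovella \cite{IPR} found stable smooth perturbations of complex polynomials. Berger \cite{Be} gave a sufficient condition for the stability of attractor-repellor maps in any dimension. It requires the singularities to be infinitesimally stable, which is not a dense condition in high dimensions. To our knowledge the question has remained open in dimensions three and higher. There is a parallel question for composed mappings. A generic map between closed manifolds is topologically stable by the Thom--Mather theorem \cite{Ma2,GWPL}, and Nakai \cite{Na1,Na2} extended this to convergent diagrams of maps under a condition on the dimensions of the manifolds.

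We answer both questions in all dimensions. Using the Malgrange preparation theorem, we show that along the relevant part of each orbit an arbitrary perturbation agrees with a member of one finite-dimensional analytic family. The member depends on the orbit, and a generic choice of parameter makes this dependence transverse to a stratification of the space of orbits. Slicing a stratified unfolding is the scheme of Thom and Mather. For composed mappings we combine it with the construction of a homeomorphism one coordinate at a time, by interpolation between the roots of polynomials, as in Varchenko \cite{Va} and in \cite{PP,MPP}.


\section{Stable maps}\label{statements}

Smooth means $C^\infty$, and a closed manifold is a compact smooth manifold without boundary. Let $M$ be a closed manifold of dimension $n\ge 1$. A map $f\in C^r(M,M)$ is \emph{$C^r$-structurally stable} if for every $g$ in some $C^r$-neighborhood of $f$ there is a homeomorphism $h$ of $M$ with $h\circ f=g\circ h$. This is an open condition.

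A \emph{sink} of $f$ is a periodic orbit whose multipliers all have modulus less than $1$. Let $A_f$ be the union of the sinks, let $B_f$ be the union of their basins, and let $J_f=M\setminus B_f$. We denote by $\cH^r$ the set of $f\in C^r(M,M)$ such that $A_f$ is finite and, for some Riemannian metric, $|Df(v)|>|v|$ for all nonzero tangent vectors $v$ at points of $J_f$. Either of $A_f$ and $J_f$ may be empty.

\begin{thm}\label{main}
For each $n$ there is an integer $r(n)$ with the following property. If $M$ is a closed manifold of dimension $n$ and $r(n)\le r\le\infty$, then $\cH^r$ is open in $C^r(M,M)$, and the $C^r$-structurally stable maps form an open dense subset of $\cH^r$.
\end{thm}

A \emph{contraction} of a connected closed manifold is a $C^1$ self-map with Lipschitz constant less than $1$ for some Riemannian metric. The $C^r$ contractions form an open subset of $\cH^r$, on which $A_f$ is a point and $J_f$ is empty.

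\begin{cor}\label{contractions}
For $r(n)\le r\le\infty$, the $C^r$-structurally stable contractions of a connected closed $n$-manifold are open and dense among its $C^r$ contractions.
\end{cor}

\begin{rem}
Some lower bound on $r$ is necessary. A contraction is not onto, so it has a critical point. It is therefore a $C^1$-limit of maps that are constant on an arc, and also of maps that are finite-to-one. Thus no contraction is $C^1$-structurally stable. We make no attempt to estimate $r(n)$.
\end{rem}

\begin{cor}
Every continuous map $S^n\to S^n$ is homotopic to a $C^\infty$-structurally stable map.
\end{cor}

\begin{proof}
Write $S^n=\R^n\cup\{\infty\}$. Represent the homotopy class by a smooth map $g$ that equals $\infty$ outside the unit ball and has $0$ as a regular value. Let $f(x)=g(x/\eta)$ with $\eta>0$ small. Then $\infty$ is a sink, and $|x|,|f(x)|\le\eta$ on $J_f$. At such points $|Df(v)|\ge c|v|/\eta$, with $c>0$ independent of $\eta$. Hence $f\in\cH^\infty$, and Theorem \ref{main} applies.
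\end{proof}

Now fix a finite rooted tree, and for each vertex $v$ other than the root let $v^+$ be the next vertex toward the root. Given a closed manifold $M_v$ for each vertex, a \emph{convergent diagram} is a collection of smooth maps $f_v:M_v\to M_{v^+}$. Two diagrams are \emph{equivalent} if there are homeomorphisms $h_v$ of $M_v$ with $h_{v^+}\circ f_v=f'_v\circ h_v$. A diagram is \emph{topologically stable} if it is equivalent to all diagrams in some $C^\infty$-neighborhood.

\begin{thm}\label{diagrams}
For every finite rooted tree and all closed manifolds $M_v$, of arbitrary dimensions, the topologically stable convergent diagrams form an open dense subset of $\prod_v C^\infty(M_v,M_{v^+})$.
\end{thm}

We use two standard facts about stratifications.
\begin{enumerate}
\item[(S1)] \emph{Thom's first isotopy lemma} (\cite{Ma1}, Proposition 11.1). Let a closed subset of a manifold be Whitney stratified. Suppose that a map to an open interval is proper on this set and is a submersion on each stratum. Then the set is trivial over the interval, by a homeomorphism that preserves the strata. Data of class $C^3$ suffice.
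\item[(S2)] \emph{Stratification of maps} (\cite{GM}, I.1.5--1.7). Let $p:X\to Y$ be a map of real analytic manifolds, and let $L\subset X$ be compact and subanalytic. If $p$ is analytic, then $Y$ has a Whitney stratification such that $L\cap p^{-1}(S)\to S$ is a locally trivial fibration for each stratum $S$.
\end{enumerate}


\section{Interpolation along fibers}

In this section we interpolate a function on the fibers of a map by polynomials whose coefficients depend differentiably on the fiber.

Let $p:X\to Y$, $\xi:X\to\R^N$, and $u:X\to\R$ be smooth maps of manifolds such that $(p,\xi)$ is an injective immersion. Let $\cE_x$ be the ring of smooth germs at $x$, with maximal ideal $\m_x$. For $x\in X$ and $L\subset X$ set
$$
Q_x=\cE_x\big/\bigl(u\,\cE_x+p^*(\m_{p(x)})\,\cE_x\bigr),\qquad
\mu(L)=\sup_{y\in Y}\ \sum_{x\in L\cap p^{-1}(y)}\dim_\R Q_x .
$$
If $u(x)\neq0$ then $Q_x=0$. If $u\equiv0$ then $\dim Q_x$ is the \emph{multiplicity} of $p$ at $x$.

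We need the Malgrange preparation theorem in the following form (\cite{GG}, IV.3, together with Nakayama's lemma). Let $F\subset p^{-1}(y)$ be finite. If finitely many germs along $F$ span $\bigoplus_{x\in F}Q_x$ over $\R$, then they generate $\bigoplus_{x\in F}\cE_x/(u)$ as an $\cE_y$-module.

Spaces of smooth functions carry their usual Fr\'echet topology.

\begin{prop}\label{interpolation}
Let $K\subset X$ be compact, with $\dim Q_x<\infty$ for all $x\in K$.
\begin{enumerate}
\item $\mu(K)$ is finite, and $\mu(W)=\mu(K)$ for some neighborhood $W$ of $K$.
\item Let $d\ge\mu(K)$. For every $a\in C^\infty(X)$ there are $c_\alpha\in C^\infty(Y)$ and $b\in C^\infty(X)$ such that
\begin{equation}\label{division}
a=\sum_{|\alpha|\le d}(c_\alpha\circ p)\,\xi^\alpha+ub\quad\text{on }K.
\end{equation}
They can be taken in any given neighborhood of zero if $a$ is close enough to zero.
\item For all $N,e,k$ there is an integer $r=r(N,e,k)\ge k$ with the following property. Suppose that $u\equiv0$, that $\dim Q_x\le e$ on $K$, and that $d\ge\mu(K)$. Then for every $a\in C^r(\R^N)$ with compact support,
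$$
a\circ\xi=\sum_{|\alpha|\le d}(c_\alpha\circ p)\,\xi^\alpha\quad\text{on }K,
$$
where the $c_\alpha\in C^k(Y)$ are supported in a fixed compact set and satisfy $\|c_\alpha\|_{C^k}\le C\|a\|_{C^r}$, with $C$ independent of $a$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $F$ be a finite subset of a fiber of $p$. Since $(p,\xi)$ is an injective immersion, polynomials in $\xi$ and in local coordinates of $Y$ realize all jets along $F$. Hence, for each $j$,
\begin{equation}\label{onto}
\R[\xi]\longrightarrow\bigoplus_{x\in F}Q_x/\m_x^jQ_x\quad\text{is onto.}
\end{equation}

For $y\in Y$ let $F_y=K\cap p^{-1}(y)\cap u^{-1}(0)$. At each $x\in F_y$ a power of $\m_x$ vanishes in $Q_x$, so $x$ is isolated in $F_y$. Thus $F_y$ is finite, and by \eqref{onto} the algebra $R_y=\bigoplus_{x\in F_y}Q_x$ is generated by $1,\xi_1,\dots,\xi_N$. Its filtration by degree increases strictly until it stops, so $R_y$ is spanned by the monomials of degree less than $\dim R_y$.

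To prove (1), choose monomials $w_i$ forming a basis of $R_y$. By the preparation theorem there is an open neighborhood $W_y$ of $F_y$ on which, modulo $u$, the function $1$ and all products $\xi_lw_i$ are combinations of the $w_i$ with coefficients pulled back from $Y$. Let $F$ be a finite subset of $W_y$ lying in one fiber. The real span of the $w_i$ in $\bigoplus_{x\in F}Q_x/\m_x^jQ_x$ contains $1$ and is stable under multiplication by the $\xi_l$. By \eqref{onto} it is the whole algebra. Since $j$ and $F$ are arbitrary, Nakayama's lemma gives $\mu(W_y)\le\dim R_y$. This remains true if we enlarge $W_y$ by adding the set $\{u\ne0\}$. Then $y$ has a compact neighborhood $V_y$ with $K\cap p^{-1}(V_y)\subset W_y$. Choose finitely many $y_i$ such that the interiors of the $V_{y_i}$ cover $p(K)$. The set
$$
W=p^{-1}\Bigl(\bigcup_i\Int V_{y_i}\Bigr)\setminus\bigcup_i\bigl(p^{-1}(V_{y_i})\setminus W_{y_i}\bigr)
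$$
is an open neighborhood of $K$, and $\mu(W)\le\max_i\dim R_{y_i}\le\mu(K)$. This gives (1).

For (2), the monomials of degree at most $d$ span $R_y$. The preparation theorem gives functions $c^y_\alpha$ near $y$ such that $a-\sum(c^y_\alpha\circ p)\xi^\alpha$ is divisible by $u$ near $F_y$. It is also divisible by $u$ wherever $u\neq0$, and hence near every point of $K$ lying over some neighborhood of $y$. A partition of unity on $Y$ now gives the $c_\alpha$, and a partition of unity on $X$ gives $b$. The right side of \eqref{division} therefore defines a continuous linear surjection from a Fr\'echet space onto the quotient of $C^\infty(X)$ by the closed ideal of functions vanishing on $K$. The last assertion of (2) is the open mapping theorem.

For (3) we first consider a model that depends only on $N$ and $e$. Let $X_0$ be the manifold of pairs $(\beta,v)\in\R^{Ne}\times\R^N$ such that
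\begin{equation}\label{model}
v_l^e+\sum_{i<e}\beta_{li}v_l^i=0,\qquad l=1,\dots,N.
\end{equation}
Take $p=\beta$, $\xi=v$, $u=0$, and the compact set $K_0=X_0\cap\{|\beta|\le1\}$, for which $\mu(K_0)\le e^N$. By (2) and homogeneity there are $r\ge k$ and $C$, depending only on $N,e,k$, such that every smooth $a$ with compact support in $\R^N$ can be written as
\begin{equation}\label{modeldivision}
a(v)=\sum_{|\alpha|\le e^N}c_\alpha(\beta)v^\alpha\ \text{ on }K_0,\qquad
\|c_\alpha\|_{C^k(|\beta|\le1)}\le C\|a\|_{C^r}.
\end{equation}
A $C^r$ function $a$ with compact support is the sum of a series of such functions $a_i$ with $\sum\|a_i\|_{C^r}\le2\|a\|_{C^r}$. So \eqref{modeldivision} holds for it too, with $c_\alpha$ of class $C^k$ and with $2C$ in place of $C$.

We return to $X$ and fix $x\in K$. A basis of $Q_x$ lifts to generators of $\cE_x$ over $\cE_{p(x)}$. In these generators, multiplication by $\xi_l-\xi_l(x)$ is given by a matrix of size at most $e$ whose value at $p(x)$ is nilpotent. By the Cayley--Hamilton theorem, $v=\xi-\xi(x)$ satisfies \eqref{model} near $x$ with coefficients $\beta\circ p$, where $\beta$ is a smooth germ vanishing at $p(x)$. Apply \eqref{modeldivision} to the translate $a(\,\cdot+\xi(x))$. This expresses $a\circ\xi$ on a neighborhood of $x$ that does not depend on $a$. Covering $K$ by finitely many such neighborhoods, with centers $x_i$ and a partition of unity $\chi_i$, we obtain
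$$
a\circ\xi=\sum_{i,\alpha}(c_{i\alpha}\circ p)\,\chi_i\,(\xi-\xi(x_i))^\alpha\quad\text{on }K.
$$
After multiplication by fixed cutoff functions on $Y$, the $c_{i\alpha}$ have the required supports and bounds. It remains to apply (2) to the finitely many smooth functions $\chi_i(\xi-\xi(x_i))^\alpha$, which do not depend on $a$.
\end{proof}


\section{Orbit spaces}

We now reduce the construction of a conjugacy to that of an isotopy of a compact space of orbits.

Let $f\in\cH^1$. Fix a metric as in the definition of $\cH^1$. We can choose open sets $U\supset A_f$ and $V\supset J_f$, constants $\lambda>1$, $\varepsilon>0$, $m\ge1$, and an open $C^1$-neighborhood $\cN$ of $f$, such that the following hold for all $g,g'\in\cN$.
\begin{enumerate}
\item[(N1)] $U$ is a union of balls with disjoint closures, one about each point of $A_f$. For suitable norms in charts, $g$ maps the closure of each ball into the next ball of its cycle by a uniform contraction.
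\item[(N2)] For $x\in V$, the closed $\varepsilon$-ball about $x$ misses $\overline U$. On this ball $g$ multiplies lengths of vectors, and distances, by at least $\lambda$.
\item[(N3)] $g^m(M\setminus V)\subset U$, and $\dist(g(x),g'(x))<(\lambda-1)\varepsilon$ for all $x$.
\end{enumerate}
Then $A_g$ is the continuation of $A_f$, and $J_g$ is the set of points whose $g$-orbit stays in $V$. In particular $g\in\cH^1$, so every $\cH^r$ is open. The critical set $C_g$ lies in $M\setminus V$, so $g^m(C_g)\subset U$.

We recall the shadowing argument of \cite{Sh}. For $x\in V$, the image under $g'$ of the closed $\varepsilon$-ball about $x$ contains the closed $\varepsilon$-ball about $g(x)$. Hence for each $x\in J_g$ there is a point $y$, unique by (N2), such that
\begin{equation}\label{shadow}
\dist\bigl((g')^k(y),g^k(x)\bigr)\le\varepsilon\quad\text{for all }k\ge0.
\end{equation}
The orbit of $y$ misses $U$, so $y\in J_{g'}$. By symmetry and uniqueness, $x\mapsto y$ is a bijection $J_g\to J_{g'}$ that conjugates $g$ to $g'$.

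We call $f$ \emph{regular} if $Df$ is invertible at every point of $\bigcup_k f^{-k}(A_f)$. In this case we shall always choose $U$ and $\cN$ so that every $g\in\cN$ embeds $\overline U$ in $U$ and satisfies $g^m(C_g)\subset U\setminus A_g$. Then all maps in $\cN$ are regular.

\begin{lem}\label{generic}
There is an integer $e=e(n)$ such that, for all $f$ in an open dense subset of $\cH^\infty$, the map $f$ is regular and every iterate of $f$ has multiplicity at most $e$ at every point.
\end{lem}

\begin{proof}
First perturb $f$ so that $Df$ is invertible on $A_f$, and choose $U$ so that the maps near $f$ embed $\overline U$. Let $A_k=f^{-k}(A_f)$, and suppose that $Df$ is invertible on $A_k$. Then $A_k$ is finite. By the relative transversality theorem, a small perturbation supported away from $A_k$ makes every point of $A_k$ a regular value. If it is small enough it does not change $A_0,\dots,A_k$, and now $Df$ is invertible on $A_{k+1}$. After $m$ steps $f^m(C_f)\subset U\setminus A_f$, so $f$ is regular. Thus the regular maps are open and dense.

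The $k$-jets of germs $\R^n\to\R^n$ of multiplicity greater than $k$ form an algebraic set. By a theorem of Tougeron \cite{To} (see also \cite{GG}, VII.2), its codimension tends to infinity with $k$. Fix $k=k(n)$ for which this codimension exceeds $n$. By Thom's transversality theorem, an open dense set of maps have multiplicity at most $k$ everywhere.

Let $x_0$ be a critical point of a regular map $f$. The points $x_i=f^i(x_0)$ are distinct, and $x_i$ is not critical for $i\ge m$. Consider the conditions that $f(x_i)=x_{i+1}$ for $i<m-1$, and that $n+1$ of the points $x_0,\dots,x_{m-1}$ are critical. They have codimension at least $(m-1)n+n+1>mn$ in the space of $m$-fold $1$-jets. By multijet transversality (\cite{GG}, II.4.13), for a dense set of regular maps each orbit contains at most $n$ critical points. This set is open, since the number of $i<m$ for which $f^i(x)$ is critical is upper semicontinuous in $(f,x)$.

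By the preparation theorem, the multiplicity of a composition is at most the product of the multiplicities. So we can take $e=k^n$.
\end{proof}

Let $f$ be regular. For $g\in\cN$ set $B_g^*=B_g\setminus\bigcup_kg^{-k}(A_g)$. Two points $x,x'$ are in the same \emph{grand orbit} if $g^i(x)=g^j(x')$ for some $i,j\ge0$. Since $g$ is injective on $U$, a grand orbit in $B_g^*$ meets $U$ in the forward orbit of a single point of $U\setminus g(U)$.

Let $(g_t)_{t\in T}$ be a family in $\cN$, parametrized by a manifold, which is either of class $C^k$ with $k\ge1$ or analytic. Its \emph{orbit space} $Z$ is the set of pairs formed by a parameter $t$ and a grand orbit in $B^*_{g_t}$, with the quotient topology. It is obtained by gluing the two ends of the compact fundamental domains $g_t(\overline U)\setminus g_t^2(U)$. Thus $Z$ is a manifold of the same class as the family, and $Z\to T$ is a proper submersion. The quotient map
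$$
\pi:\{(t,x)\ ;\ x\in B^*_{g_t}\}\longrightarrow Z
$$
is defined on an open subset of $T\times M$. It is a local diffeomorphism at the points with $x\in U$. Elsewhere it is given by $\pi(t,x)=\pi(t,g_t^j(x))$ with $j$ large, so it has the same class as the family.

Suppose that a space is trivialized over an interval $I$, that is, identified with a product $I\times Z_0$ by a homeomorphism over $I$. We call the sets $I\times\{z\}$ the \emph{leaves} of the trivialization.

\begin{prop}\label{lifting}
Let $(f_s)_{s\in I}$ be a $C^1$ family in $\cN$ over an open interval. Suppose that its orbit space has a trivialization over $I$ such that, for every leaf $\ell$, the projection $\pi^{-1}(\ell)\to I$ is a local homeomorphism at each point $(s,x)$ with $x\in C_{f_s}$. Then the maps $f_s$ are all topologically conjugate.
\end{prop}

\begin{proof}
It suffices to show that the conjugacy class is locally constant, say near $s=0$. Write $A_s,B_s,B^*_s,J_s$ for the sets associated to $f_s$, and let $F(s,x)=(s,f_s(x))$.

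The set $\{(s,x)\ ;\ x\in B_s\}$ is partitioned into the sets $\pi^{-1}(\ell)$ and the set $\{(s,x)\ ;\ x\in B_s\setminus B_s^*\}$. Let $L$ be any member of this partition. Then $F^{-1}(L)=L$, and $L\to I$ is a local homeomorphism. Indeed, this is clear in $I\times U$, and it is assumed at the critical points. At the remaining points $F$ is a local diffeomorphism, so it follows by induction on the time of entry into $U$.

Let $D=[-\delta,\delta]\subset I$. A \emph{track} is a continuous map $\gamma:D\to M$ whose graph lies in one of the sets $L$. The graph of a track is open in the part $L_D$ of $L$ over $D$. Hence two tracks that agree at one parameter are equal. The map $F$ carries tracks to tracks. Moreover $F^{-1}(\operatorname{graph}\gamma)$ is compact and open in $L_D$, so it is a finite covering of $D$, possibly empty. Thus
\begin{equation}\label{preimage}
F^{-1}(\operatorname{graph}\gamma)\ \text{ is a finite disjoint union of graphs of tracks.}
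\end{equation}
It follows that if one point of a grand orbit of $f_s$ lies on a track, then all of its points do.

The compact set $E=f_0(\overline U)\setminus f_0^3(U)$ lies in $U\setminus A_0$, and its interior meets every grand orbit in $B_0^*$. Lift the leaves by local inverses of $\pi$. For $\delta$ small this gives, for every $x\in E$, a track $\gamma_x$ in $U$ with $\gamma_x(0)=x$, depending continuously on $x$. The continuations of the points of $A_0$ are also tracks. Together these tracks meet every grand orbit in $B_s$, for every $s\in D$. So every $(s,x)$ with $s\in D$ and $x\in B_s$ lies on exactly one track. For $x\in B_0$ let $\gamma_x$ be the track through $(0,x)$. Then $h_s(x)=\gamma_x(s)$ defines a bijection $B_0\to B_s$ with $h_s\circ f_0=f_s\circ h_s$.

We claim that $x\mapsto\gamma_x$ is continuous on $B_0$, for uniform convergence. It is continuous on $\Int E$, and hence on the forward images of $\Int E$, because $f_0$ embeds $U$. It is continuous at $A_0$, because $\gamma_x(s)\in f_s^k(U)$ for $x\in f_0^k(E)$, and the sets $f_s^k(U)$ shrink uniformly to $A_s$. Finally, continuity at $f_0(x)$ implies continuity at $x$. Indeed, for $x'$ near $x$ the graph of $\gamma_{x'}$ lies in a small neighborhood of $F^{-1}(\operatorname{graph}\gamma_{f_0(x)})$. By \eqref{preimage} and connectedness it lies near the graph of $\gamma_x$. Every point of $B_0$ has an iterate in $A_0$ or in a forward image of $\Int E$, so the claim follows.

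Decrease $\delta$ so that
\begin{equation}\label{close}
\dist(h_s(x),x)<\varepsilon\quad\text{for all }s\in D
\end{equation}
holds on the compact set $M\setminus V\subset B_0$. Let $x\in V\cap B_0$, and suppose that \eqref{close} holds at $f_0(x)$. If it failed at $x$, we would have $\dist(h_s(x),x)=\varepsilon$ for some $s$. Then (N2) and (N3) would give
$$
\lambda\varepsilon\le\dist\bigl(f_s(h_s(x)),f_s(x)\bigr)=\dist\bigl(h_s(f_0(x)),f_s(x)\bigr)<\varepsilon+(\lambda-1)\varepsilon,
$$
which is absurd. By induction on the time of exit from $V$, \eqref{close} holds on all of $B_0$.

Extend $h_s$ by the bijection $J_0\to J_s$ given by \eqref{shadow}. We obtain a bijection of $M$ that conjugates $f_0$ to $f_s$ and moves points by at most $\varepsilon$. Suppose that $x_i\to x\in J_0$ and $h_s(x_i)\to y$. Then $\dist(f_s^k(y),f_0^k(x))\le\varepsilon$ for all $k$, so $y=h_s(x)$. Thus $h_s$ is continuous on the compact space $M$, and it is a homeomorphism.
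\end{proof}


\section{Construction of stable maps}

By Whitney's embedding theorem we may assume that $M$ is an analytic submanifold of $\R^N$, with $N=2n+1$. Let $\rho$ be the nearest point retraction of a tubular neighborhood onto $M$. It is analytic, so by polynomial approximation the analytic maps are dense in every $C^r(M,M)$.

Let $f$ be an analytic map in the open dense set of Lemma \ref{generic}. We first isolate a compact set that carries all the relevant orbit segments. Choose an open subanalytic set $O$, with closure in $B_f^*$, that contains $C_f$ and $f(\overline U)\setminus f^2(U)$. There are $j,k$ with $f^j(\overline O)\subset U\setminus f^k(\overline U)$. Let $K\subset B_f^*$ be a compact neighborhood of $\bigcup_{i\le j+k}f^i(\overline O)$. After shrinking $\cN$, every $g\in\cN$ satisfies the following.
\begin{enumerate}
\item[(K1)] $C_g\subset O\subset K\subset B_g^*$, and $O\cap U$ meets every grand orbit in $B_g^*$.
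\item[(K2)] If $x,x'\in O$ are in the same grand orbit, then their forward orbits reach a common point without leaving $K$.
\end{enumerate}
For (K2), note that $g^j(x)$ and $g^j(x')$ lie in $U\setminus g^k(U)$. So one of them is the image of the other under fewer than $k$ iterations.

Let $d=\mu(K)$, where $p$ is the quotient map of $B_f^*$, $\xi$ is the inclusion in $\R^N$, and $u=0$. This number is finite by Proposition \ref{interpolation}(1). Let $P_t:\R^N\to\R^N$ be the polynomial map of degree at most $d$ with coefficient vector $t\in\R^q$. For $t$ in a small open ball $T$ about the origin, set
\begin{equation}\label{family}
g_t(x)=\rho\bigl(f(x)+P_t(x)\bigr).
\end{equation}
This is an analytic family, contained in $\cN$ and in the open set of Lemma \ref{generic}. Let $\cZ$ be its orbit space, with quotient map $\Pi$ and projection $\pr:\cZ\to T$.

The multiplicity of $\Pi$ at $(t,x)$ is that of a high iterate of $g_t$ at $x$, so it is at most $e$. For $p=\Pi$ and $\xi(t,x)=x$ we have $\mu(\{0\}\times K)=d$. By Proposition \ref{interpolation}(1) there is a closed ball $T_0\subset T$ about the origin with
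\begin{equation}\label{mubound}
\mu(T_0\times K)=d.
\end{equation}

Apply (S2) to $\Pi$ and $T_0\times\overline O$, on which $\Pi$ has finite fibers. We obtain a Whitney stratification $\cS$ of $\cZ$ such that, for every stratum $S$,
\begin{equation}\label{etale}
\Pi:\ \Pi^{-1}(S)\cap(\Int T_0\times O)\longrightarrow S\quad\text{is a local homeomorphism.}
\end{equation}
Set $r(n)=r(2n+1,e(n),3)$, with the notation of Proposition \ref{interpolation}(3).

\begin{prop}\label{stable}
If $t_0\in\Int T_0$ is a regular value of the restriction of $\pr$ to every stratum of $\cS$, then $g_{t_0}$ is $C^{r(n)}$-structurally stable.
\end{prop}

\begin{proof}
Let $r=r(n)$, and let $g$ be $C^r$-close to $g_{t_0}$. Put $w=f+P_{t_0}$, so that $w(x)-g_{t_0}(x)$ is normal to $M$ at $g_{t_0}(x)$. Let $\nu(x)$ be the orthogonal projection of this vector to the normal space at $g(x)$, and let $a=g+\nu-w$. Then $a:M\to\R^N$ is $C^r$-small, and $\rho\circ(w+a)=g$. The maps
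$$
f_s=\rho\circ(w+sa),\qquad s\in I=(-1,2),
$$
form a $C^r$ family in $\cN$ with $f_0=g_{t_0}$ and $f_1=g$. Let $Z$ be its orbit space and $\pi$ its quotient map. We shall verify the hypothesis of Proposition \ref{lifting}.

Extend $a$ to a $C^r$-small map on $\R^N$ with compact support, and apply Proposition \ref{interpolation}(3) to its components, using \eqref{mubound}. We obtain a $C^3$-small map $c:\cZ\to\R^q$ such that
\begin{equation}\label{interpolate}
a(x)=P_{c(\Pi(t,x))}(x)\quad\text{for all }(t,x)\in T_0\times K.
\end{equation}
Consider
$$
Z'=\{(s,\zeta)\in I\times\cZ\ ;\ \pr(\zeta)=t_0+s\,c(\zeta)\}.
$$
The fiber $\pr^{-1}(t_0)$ is compact and transverse to the strata. By Whitney's condition (a), if $c$ is small enough then, for all $s\in I$, the map $\pr-s\,c$ is a submersion on every stratum in a fixed neighborhood of this fiber. Hence $Z'$ is a $C^3$ manifold, Whitney stratified by the sets $Z'\cap(I\times S)$. Its projection to $I$ is proper and is a submersion on each stratum. By (S1), $Z'$ has a trivialization over $I$ such that each leaf lies in some $I\times S$.

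Next we compare $Z$ with $Z'$. For $(s,x)\in I\times K$ and $c$ small, the map $t\mapsto t_0+s\,c(\Pi(t,x))$ is a uniform contraction of $T_0$ into its interior. Let $\theta(s,x)$ be its fixed point. It depends continuously on $(s,x)$. By \eqref{family} and \eqref{interpolate},
\begin{equation}\label{agree}
g_{\theta(s,x)}(x)=\rho\bigl(w(x)+s\,a(x)\bigr)=f_s(x).
\end{equation}
Suppose that $f_s(x)$ also lies in $K$, and write $t=\theta(s,x)$. By \eqref{agree} we have $\Pi(t,f_s(x))=\Pi(t,x)$. The uniqueness of the fixed point then gives $\theta(s,f_s(x))=t$. Thus the map
$$
(s,x)\longmapsto\bigl(s,\Pi(\theta(s,x),x)\bigr)\in Z'
$$
is constant along the orbit segments of $f_s$ that lie in $K$. Let $\Theta$ be its restriction to $I\times O$. By (K1) and (K2) there is a unique map $\iota:Z\to Z'$ over $I$ such that $\Theta=\iota\circ\pi$ on $I\times O$.

The map $(s,x)\mapsto(s,\theta(s,x),x)$ is a homeomorphism from $I\times O$ onto the full inverse image of $Z'$ under
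$$
\id\times\Pi:\ I\times\Int T_0\times O\longrightarrow I\times\cZ .
$$
It identifies $\Theta$ with the restriction of $\id\times\Pi$. This has two consequences. First, $\Theta$ is a local homeomorphism on $I\times(O\cap U)$. Second, by \eqref{etale}, $\Theta^{-1}(\ell')\to\ell'$ is a local homeomorphism for every leaf $\ell'$ of $Z'$.

The map $\pi:I\times(O\cap U)\to Z$ is a surjective local homeomorphism. By the first consequence, $\iota$ is a local homeomorphism. It is proper, because $Z\to I$ is proper. So it is a finite covering of a union of components of $Z'$, and the trivialization of $Z'$ lifts to a trivialization of $Z$. If $\ell$ is a leaf of $Z$ over the leaf $\ell'$, then $\ell$ is open in $\iota^{-1}(\ell')$. Hence $\pi^{-1}(\ell)\cap(I\times O)$ is open in $\Theta^{-1}(\ell')$. By the second consequence, its projection to $I$ is a local homeomorphism. Since $O$ contains the critical points of every $f_s$, Proposition \ref{lifting} shows that $g$ is conjugate to $g_{t_0}$.
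\end{proof}

\subsection{Proof of Theorem \ref{main}}
We have seen that $\cH^r$ is open. By Lemma \ref{generic}, every map in $\cH^r$ can be $C^r$-approximated by an analytic map $f$ as above. By Sard's theorem there are parameters $t_0$ arbitrarily near the origin that satisfy the hypothesis of Proposition \ref{stable}. The corresponding maps $g_{t_0}$ tend to $f$ in the $C^\infty$ topology. They are $C^{r(n)}$-structurally stable, and therefore $C^r$-structurally stable for all $r\ge r(n)$.
\qed


\section{Construction of stable diagrams}

The maps of a diagram need not have finite fibers. In this section we remove the dimensions of the fibers one at a time, interpolating at each step only over a hypersurface.

Let $Z$ be a closed manifold and $\Delta=[-1,1]$. For $0\le i\le N$ fix a finite partition $\cS_i$ of a Euclidean space $\R^{q_i}$, $q_i\ge1$, into semialgebraic sets, which we call \emph{pieces}. A \emph{system} is a sequence $\tau=(\tau_0,\dots,\tau_N)$ of smooth maps $\tau_i:Z\times\Delta^i\to\R^{q_i}$. Two systems $\tau,\tau'$ are \emph{equivalent} if there are homeomorphisms $\varphi_i$ of $Z\times\Delta^i$ such that
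\begin{enumerate}
\item the $\varphi_i$ commute with the projections that forget the last coordinate,
\item $\tau_i(w)$ and $\tau_i'(\varphi_i(w))$ lie in the same piece, for all $i$ and $w$.
\end{enumerate}
A system is \emph{stable} if it is equivalent to all systems in some $C^\infty$-neighborhood.

\begin{prop}\label{systems}
Stable systems are dense.
\end{prop}

\begin{proof}
We use induction on $N$, for all choices of partitions at once. For $N=0$, refine $\cS_0$ to a semialgebraic Whitney stratification. A generic small translation makes $\tau_0$ transverse to the strata. If $\tau_0'$ is close to $\tau_0$, then all the maps $\tau_0+s(\tau_0'-\tau_0)$, $-1<s<2$, are transverse to the strata, and (S1) gives the equivalence.

Let $N\ge1$, $Y=Z\times\Delta^{N-1}$, and $q=q_N$. Choose a nonconstant polynomial $H$ on $\R^q$ that vanishes on the boundary of every piece of $\cS_N$. A connected set on which $H$ has no zero lies in a single piece.

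\emph{Step 1. Polynomial approximation.} We may assume that each $\tau_N(y,\cdot)$ is a polynomial map $\R\to\R^q$ of degree at most $d_0$, with $d_0>\dim Y$. Among such maps $P$, those with $H\circ P\equiv0$ form an algebraic set of codimension at least $d_0+1$, as one sees by evaluating at $d_0+1$ points. After adding a small polynomial map independent of $y$, we may therefore assume that no $H\circ\tau_N(y,\cdot)$ vanishes identically.

Put $d=d_0\deg H$. Let $\Omega$ be the set of polynomial maps $P$ of degree at most $d+1$ such that $H\circ P$ has at most $d$ zeros in $\Delta$, counted with multiplicity. It contains every $\tau_N(y,\cdot)$, and it is open by Rouch\'e's theorem. Choose a small $v\in\R^q$ at which the top homogeneous part of $H$ is nonzero. Let $\cA$ be the affine space of maps
$$
P(x)=vx^{d+1}+(\text{terms of degree at most }d).
$$
Then $\sigma(y)(x)=\tau_N(y,x)+vx^{d+1}$ defines a smooth map $\sigma:Y\to\cA\cap\Omega$.

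\emph{Step 2. A partition of $\cA$.} For $P\in\cA$ the polynomial $H\circ P$ has a fixed degree $m$ and a fixed leading coefficient. Take the real parts of its $m$ complex roots, replace each by the nearest point of $\Delta$, and order them. Adding the endpoints, we obtain continuous semialgebraic functions
$$
-1=\zeta_0(P)\le\zeta_1(P)\le\dots\le\zeta_m(P)\le\zeta_{m+1}(P)=1.
$$
Record for each $P$ the equalities among the $\zeta_i$, and the pieces of $\cS_N$ that contain the points $P(\zeta_i)$ and $P((\zeta_i+\zeta_{i+1})/2)$. These data define a finite semialgebraic partition $\cS'$ of $\cA$.

Let $P$ and $P'$ lie in the same piece of $\cS'$. Define a homeomorphism $L_{P,P'}$ of $\Delta$ by
$$
(1-t)\zeta_i(P)+t\,\zeta_{i+1}(P)\longmapsto(1-t)\zeta_i(P')+t\,\zeta_{i+1}(P'),\qquad 0\le t\le1 .
$$
There is no zero of $H\circ P$ strictly between consecutive $\zeta_i(P)$, and likewise for $P'$. So $P(x)$ and $P'(L_{P,P'}(x))$ always lie in the same piece of $\cS_N$. Moreover $L_{P,P'}(x)$ is continuous on the set of all triples $(P,P',x)$ for which it is defined. To check this on a convergent sequence, pass to a subsequence on which $i$ is constant and $t$ converges.

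\emph{Step 3. The stable system.} Apply the inductive hypothesis to
\begin{equation}\label{shorter}
\bigl(\tau_0,\dots,\tau_{N-2},(\tau_{N-1},\sigma)\bigr),
\end{equation}
with the partition $\cS_{N-1}\times\cS'$ at the last level. After a small perturbation we may assume that \eqref{shorter} is stable, and that $\sigma$ still takes values in $\cA\cap\Omega$. Redefine $\tau_N(y,x)=\sigma(y)(x)$. The resulting system $\tau$ is as close as we wish to the original one. We show that it is stable.

Let $\tau'$ be close to $\tau$, and extend $\tau_N'-\tau_N$ to a small smooth map on $Z\times\R^N$. Let $\mathcal K\subset\cA\cap\Omega$ be a compact neighborhood of $\sigma(Y)$ in $\cA$. We apply Proposition \ref{interpolation}(2) on $(Z\times\R^{N-1})\times\cA\times\R$ with
$$
p(y,P,x)=(y,P),\qquad\xi=x,\qquad u=H(P(x)),\qquad K=Y\times\mathcal K\times\Delta .
$$
Here $\mu(K)\le d$ by the definition of $\Omega$. We obtain, on $K$,
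$$
\tau_N'(y,x)=\sigma(y)(x)+c(y,P)(x)+H(P(x))\,b(y,P,x),
$$
where $c(y,P)$ is a polynomial map of degree at most $d$, and $c,b$ are smooth and small. By the contraction principle, the equation $P=\sigma(y)+c(y,P)$ has a smooth solution $P=\sigma'(y)\in\mathcal K$ that is $C^\infty$-close to $\sigma$. Writing $z=\sigma'(y)(x)$, we get
$$
\tau_N'(y,x)=z+H(z)\,b(y,\sigma'(y),x).
$$
The points $\tau_N'(y,x)$ and $z$ lie in the same piece of $\cS_N$. Indeed, they are equal if $H(z)=0$. Otherwise, since $z$ is bounded and $b$ is uniformly small,
$$
|H(z+tH(z)b)-H(z)|\le C|b|\,|H(z)|<|H(z)|\qquad(0\le t\le1),
$$
so $H$ has no zero on the segment joining them.

Since \eqref{shorter} is stable, there is an equivalence $\varphi_0,\dots,\varphi_{N-1}$ from it to the system $(\tau'_0,\dots,\tau'_{N-2},(\tau'_{N-1},\sigma'))$. For $y'=\varphi_{N-1}(y)$, the maps $\sigma(y)$ and $\sigma'(y')$ lie in the same piece of $\cS'$. So we can set
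$$
\varphi_N(y,x)=\bigl(y',L_{\sigma(y),\sigma'(y')}(x)\bigr).
$$
By Step 2 this is a continuous bijection of $Y\times\Delta$, hence a homeomorphism. It completes an equivalence from $\tau$ to $\tau'$.
\end{proof}

\subsection{Proof of Theorem \ref{diagrams}}
Openness holds by definition. Let $M_j$ be the disjoint union of the manifolds $M_v$ with $v$ at distance $j$ from the root; its components may have different dimensions. A diagram is then a chain of maps $f_j:M_j\to M_{j-1}$, $1\le j\le l$. It suffices to approximate it by a chain that is stable under homeomorphisms preserving every component.

By Nash's theorem \cite{N}, we may take $M_j$ to be a smooth semialgebraic submanifold of the interior of a cube $\Delta^{N_j}$. Let $\rho_j:U_j\to M_j$ be the nearest point retraction of a small open semialgebraic tubular neighborhood. Extend $f_j$ to a smooth map $\tilde f_j:\R^{N_j}\to\R^{N_{j-1}}$. On $W_j=M_0\times\Delta^{N_1}\times\dots\times\Delta^{N_j}$ define
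$$
\omega_j(x_0,\dots,x_j)=\bigl(x_j,\tilde f_j(x_j),x_{j-1}\bigr),\qquad j\ge1,
$$
and let
$$
\Sigma_j=\{(a,b,c)\in M_j\times U_{j-1}\times U_{j-1}\ ;\ \rho_{j-1}(b)=\rho_{j-1}(c)\}.
$$
Partition the target of $\omega_j$ into the complement of $\Sigma_j$ and the parts of $\Sigma_j$ over the components of $M_j$. We regard $\omega=(\omega_j)$ as a system over $Z=M_0$, using partitions with a single piece at all other levels.

Any system $\omega'$ determines sets
$$
\Gamma_0(\omega')=M_0,\qquad
\Gamma_j(\omega')=\bigl(\Gamma_{j-1}(\omega')\times\Delta^{N_j}\bigr)\cap(\omega'_j)^{-1}(\Sigma_j),
$$
with projections $\Gamma_j(\omega')\to\Gamma_{j-1}(\omega')$. An equivalence of systems restricts to homeomorphisms of these sets. These homeomorphisms commute with the projections and preserve the labeling by components of $M_j$.

The set $\Gamma_j(\omega)$ is the image of the embedding $e_j:M_j\to W_j$ given by $e_0=\id$ and $e_j(x)=(e_{j-1}(f_j(x)),x)$. The restriction of $\omega_j$ to $\Gamma_{j-1}(\omega)\times\Delta^{N_j}$ misses $\overline{\Sigma}_j\setminus\Sigma_j$. It is transverse to $\Sigma_j$, because $x_j\in\Delta^{N_j}$ and $x_{j-1}\in M_{j-1}$ vary independently on this set. It follows by induction on $j$ that, for $\omega'$ close to $\omega$, the set $\Gamma_j(\omega')$ is the image of an embedding $e_j'$ close to $e_j$, with $e'_0=\id$. We can write
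$$
e_j'=(e'_{j-1}\circ f_j',\ \eta_j),\qquad\eta_j:M_j\to\Delta^{N_j},
$$
for a chain $f'$ close to $f$. By Proposition \ref{systems} we may choose $\omega'$ stable. We claim that $f'$ is then stable.

Let $f''$ be close to $f'$. Put $e''_0=\id$ and $e''_j=(e''_{j-1}\circ f''_j,\eta_j)$. Nearby embeddings of a closed manifold differ by an ambient diffeomorphism close to the identity \cite{Pa}. We apply this in the interior of $\Gamma_{j-1}(\omega')\times\Delta^{N_j}$, with compact support, and extend through a tubular neighborhood. We obtain a diffeomorphism $D_j$ of $W_j$, close to the identity, that preserves $\Gamma_{j-1}(\omega')\times\Delta^{N_j}$ and satisfies $D_j\circ e_j'=(e'_{j-1}\circ f''_j,\eta_j)$. Define
$$
E_0=\id,\qquad E_j=(E_{j-1}\times\id)\circ D_j,\qquad\omega''_j=\omega'_j\circ E_j^{-1}.
$$
By induction, $E_j\circ e_j'=e''_j$ and $\Gamma_j(\omega'')=E_j(\Gamma_j(\omega'))=e''_j(M_j)$. Thus the chain determined by $\omega''$ is $f''$. The system $\omega''$ is close to $\omega'$, so it is equivalent to $\omega'$. Hence $f''$ is equivalent to $f'$.
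\qed


\end{document}
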